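\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lv}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf On the everywhere regularity of continuous CR mappings between CR manifolds of hypersurface type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a continuous transversal CR mapping from a strongly pseudoconvex hypersurface of CR dimension $n$ into a Levi-nondegenerate hypersurface with at most $n$ Levi eigenvalues of each sign is smooth at every point, and real analytic if the hypersurfaces are. For abstract sources we prove smoothness at every point for mappings of class $C^1$.
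\end{abstract}

\section{Introduction}

Let $M$ be a Levi-nondegenerate CR manifold of hypersurface type and CR dimension $n$. Let $M'\subset\C^{N+1}$, $N>n\ge1$, be a Levi-nondegenerate hypersurface with at most $n$ Levi eigenvalues of each sign. Berhanu and Xiao [BX2] proved that a CR transversal mapping $F:M\to M'$ of class $C^{N-n+1}$ is smooth on a dense open set, and real analytic on such a set when the manifolds are real analytic. Their examples show that both transversality and the condition on the signature are needed. Here we remove the two other restrictions, the exceptional set and the initial differentiability. When $M$ is a hypersurface, $F$ need only be continuous. Transversality is then expressed by an inequality which is equivalent to the usual condition for $C^1$ mappings and which prescribes no modulus of continuity. When $M$ is abstract, $C^1$ suffices, and so does any H\"older exponent above $1/2$.

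These results belong to the study of the reflection principle; see [Fe], [Fo] and the book [BER]. Continuous CR mappings between strongly pseudoconvex hypersurfaces of equal dimension are smooth [PT], but this fails for spheres in codimension one [Do]. Besides [BX2], the closest results in positive codimension are those of [BX1], [KLX], [Mi2], [LM1], [LM3] and [GL]. They treat other targets, many of them more general, and typically give regularity on a dense open set from a number of derivatives that grows with the codimension. Regularity at every point is known for certain real analytic strongly pseudoconvex targets [Mi1], [PS]. For mappings between balls, the initial regularity was lowered to $C^2$ in small codimension in [Hu], and to H\"older exponents above $1/2$ for highly symmetric mappings in [H+].

We use several known ideas. These are Pinchuk's scaling method, the proof of Schauder estimates by blowing up [Si], rationality along Segre varieties [Fo], and the CR Gauss equation with the rank count of Huang's lemma [Hu], [EHZ]. Our maximum principles are of Ahlfors--Schwarz type. They use a null direction of the second fundamental form, in the range of dimensions of the theorem of Cao and Mok [CM]. Lemma \ref{degree} is a complex analogue of the fact that achronal hypersurfaces in Lorentzian geometry are graphs.

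Section 2 contains the statements and some facts about the Heisenberg group. In Section 3 we pass from continuity to a H\"older exponent above $1/2$; the indefinite signature is essential in this step. Section 4 reduces smoothness to a Liouville theorem, which is proved in Section 5. Section 6 treats the real analytic case.

\section{Main results and preliminaries}

Throughout, $M'\subset\C^{N+1}$ is a smooth Levi-nondegenerate hypersurface of signature $(l,N-l)$, where
\begin{equation}\label{sig}
N>n\ge1,\qquad l\le n,\qquad N-l\le n .
\end{equation}
Let $\rho$ be a local defining function of $M'$, let $\Lv$ be its complex Hessian, and let
$$\Pi(P,Q)=\rho(Q)+\sum\rho_{W_a}(Q)(P-Q)_a+\tfrac12\sum\rho_{W_aW_b}(Q)(P-Q)_a(P-Q)_b$$
be its Levi polynomial. By Taylor's formula, up to errors $O(|P-Q|^3)$,
\begin{equation}\label{taylor}
\Pi(P,Q)=\overline{\Pi(Q,P)},\qquad \rho(P)+\rho(Q)=2\re\Pi(P,Q)+\Lv(P-Q,P-Q).
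\end{equation}

\begin{Definition}\label{deftr}
Let $M$ be strongly pseudoconvex. A continuous CR mapping $F:M\to M'$ is \emph{transversal} if every point of $M$ has a neighborhood on which, for some $c>0$,
\begin{equation}\label{tr}
|\Pi(F(p),F(q))|>c\,|F(p)-F(q)|^2\qquad\text{whenever }p\ne q .
\end{equation}
\end{Definition}

Thus $F$ is locally injective, and $F(p)$ stays away from the approximate Segre variety of $F(q)$. The condition does not depend on $\rho$ or on the coordinates, since a change of these multiplies $\Pi$ by a unit and adds a cubic error. Our main result is the following.

\begin{theorem}\label{main}
Let $M\subset\C^{n+1}$ be a smooth strongly pseudoconvex hypersurface and let $M'$ satisfy \eqref{sig}. Then every continuous transversal CR mapping $F:M\to M'$ is $C^\infty$ and CR transversal at every point of $M$.
\end{theorem}

\begin{theorem}\label{abs}
Let $M$ be a smooth abstract Levi-nondegenerate CR manifold of hypersurface type and CR dimension $n$, and let $M'$ satisfy \eqref{sig}. Then every CR transversal CR mapping $F:M\to M'$ of class $C^1$ is $C^\infty$ on all of $M$.

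If $M$ is strongly pseudoconvex, it suffices that $F$ be a CR mapping of class $C^\gamma$, $\gamma>1/2$, such that the Hermitian form $L\mapsto\Lv(LF,LF)$ on $T^{1,0}M$ is definite at every point.
\end{theorem}

The derivatives $LF$ in the last statement are continuous, by Lemma \ref{twice}.

\begin{theorem}\label{an}
Suppose, in Theorem \ref{main} or \ref{abs}, that $M\subset\C^{n+1}$ and $M'$ are real analytic. Then $F$ extends holomorphically to a neighborhood of every point of $M$.
\end{theorem}

\begin{remark}\label{rem}\rm
Let $F$ be $C^1$, and let $\theta,\theta'$ be contact forms. Then $F^*\theta'=\lambda\theta$, and CR transversality means $\lambda\neq0$. The identity $F^*d\theta'=d(\lambda\theta)$ holds in distributions. It shows that $\Lv(LF,LF)$ is $\lambda$ times the Levi form of $M$, suitably normalized. Next, along a complex tangential $C^1$ curve $\gamma$ in $M'$, the equation $\partial\rho(\gamma)\gamma'=0$ gives
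\begin{equation}\label{curve}
\tfrac{d}{dt}\Pi(\gamma(t),\gamma(0))=-\Lv(\gamma'(t),\gamma(t)-\gamma(0))+O(t^2).
\end{equation}
Suppose that $M$ is strongly pseudoconvex and $\lambda\ne0$. Join $q$ to $p$ by a complex tangential arc of length $t_1$ followed by a transversal arc of length $t_2$. Up to $o(t_1^2+t_2)$, the real and imaginary parts of $\Pi(F(p),F(q))$ have sizes $t_1^2$ and $t_2$. So \eqref{tr} holds. The converse is part of Theorem \ref{main}.
\end{remark}

If the Levi form of $M$ is indefinite, CR functions are smooth (see [BX1, Theorem 2.9]), and in the real analytic case they extend holomorphically by Lewy's theorem. So we assume from now on that $M$ is strongly pseudoconvex. For $n\ge3$ such an abstract manifold is locally embeddable (Kuranishi, Akahori; see [We]), and Theorem \ref{main} applies to it. We do not treat H\"older exponents $\le1/2$ on nonembeddable manifolds with $n\le2$. By Examples 2.5 and 2.6 of [BX2], neither \eqref{sig} nor transversality can be omitted from any of the three theorems.

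\medskip
We now collect what we need about the Heisenberg group. Let $\Omega\subset\C^{n+1}$ be the domain $y:=\im w-|z|^2>0$, and let $\HH=\partial\Omega$, with coordinates $z$ and $t=\re w$. The fields $L_a=\partial_{z_a}+i\bar z_a\partial_t$, $\bar L_a$ and $T=\partial_t$ are left invariant, and $[\bar L_a,L_b]=2i\delta_{ab}T$. The gauge $|x|=|w|^{1/2}$ defines a left invariant metric $d$, with balls $B(p,r)$. Put $\tau_{p,r}(z,t)=p\cdot(rz,r^2t)$. A polynomial on $\HH$ is a polynomial in $z,\bar z,t$, where $t$ has degree $2$, and $\cP_m$ is the space of those of degree $\le m$.

A CR distribution on $\HH$ extends holomorphically to $\Omega$, with locally polynomial growth in $1/y$, and the extension depends continuously on the distribution. If it is continuous, its supremum on $B(0,r)$ bounds the extension on $\{|w|<r^2\}$. (See [BER, Chapter VII], and use the discs in the slices $w=\mathrm{const}$.)

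Let $\cA_m$ be the space of distributions $u$ with $\bar L^\beta u=0$ for $|\beta|=m+1$. These are the sums $\sum_{|\beta|\le m}\bar z^\beta h_\beta$ with $h_\beta$ CR, and
\begin{equation}\label{coef}
h_\beta=\sum_\gamma\frac{(-\bar z)^\gamma}{\beta!\,\gamma!}\,\bar L^{\beta+\gamma}u .
\end{equation}
If the $\bar L^\beta u$, $|\beta|=m+1$, are merely polynomials, \eqref{coef} shows that $u$ is in $\cA_m$ up to a polynomial. A finite sum $\sum\bar z^\beta h_\beta$ on $\Omega$, with $h_\beta$ holomorphic, will be called \emph{polyanalytic}. On such functions $L_a$ acts as $\partial_{z_a}+2i\bar z_a\partial_w$. They are holomorphic in $w$, so the theory of one variable gives two facts. The extension of $u\in\cA_m$ is locally bounded up to any open set on which $u$ is locally bounded. A polyanalytic function which is bounded near an open subset of $\HH$ has vertical limits almost everywhere on it, and these vanish only on a null set unless the function is zero.

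For continuous $f$, set $e_m(f;p,r)=\min_{P\in\cP_m}\sup_{B(p,r)}|f-P|$. The \emph{exponent} of $f$ at $p_0$ is the supremum of the $\sigma$ such that $e_{\lfloor\sigma\rfloor}(f;p,r)=O(r^\sigma)$ uniformly for $p$ near $p_0$. Suppose that $e_m(f;p,r)\le Cr^\sigma$ near $p_0$, with $\sigma>0$ not an integer. Let $P_{p,r}\in\cP_m$ be a best approximation of $f\circ\tau_{p,r}$ on $B(0,1)$. Comparing consecutive dyadic scales gives the standard consequences (cf. [Kr]):
\begin{itemize}
\item If $D$ is left invariant and homogeneous of degree $i<\sigma$, then $Df$ is H\"older continuous, with bounds controlled by $C$ and $\sup|f|$. Also $r^{-i}DP_{p,r}\to Df(p_0)$ as $(p,r)\to(p_0,0)$.
\item $f$ has Taylor polynomials with remainder $O(d^\sigma)$, and the part of degree $i$ of $P_{p,r}$ is $O(r^{\min(i,\sigma)})$.
\end{itemize}
In particular $f$ is smooth on any open set on which its exponent is everywhere infinite.

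\begin{lemma}\label{peak}
Let $f$ have exponent $s\in(0,\infty)$ at $p_0$, and let $m=\lfloor s\rfloor$. There are $p_j\to p_0$, $r_j\to0$ and $\ep_j=r_j^{s+o(1)}$ such that, with $P_j=P_{p_j,r_j}$, the functions
$$U_j=\ep_j^{-1}(f\circ\tau_{p_j,r_j}-P_j)$$
converge locally uniformly, together with their left invariant derivatives of degree $<s$. The limit $U$ is not a polynomial, and $e_m(U;p,r)\le2r^s$ for all $p,r$. If the $\bar L_aU$ are polynomials, then $U$ is CR up to an element of $\cP_m$.
\end{lemma}

\begin{proof}
For $x=(p,r)$ and $x'=(p',r')$ put $g(x)=r^{-s}e_m(f;p,r)$ and $W(x,x')=(r+r'+d(p,p'))^2/(rr')$. Then $W\ge4$ and $W(x,x'')\le W(x,x')W(x',x'')$. Fix a small $\eta>0$. We have $g\le r^{-\eta^2}$ on a neighborhood $V$ of $(p_0,0)$, and $g(x_*)\ge r_*^{\eta^2}$ at points $x_*$ arbitrarily close to $(p_0,0)$. Choose $x_1$ at which $g\,W(\cdot,x_*)^{-\eta}$ is at least half of its supremum over $V$. Since $g(x)\le r_*^{-\eta^2}W(x,x_*)^{\eta^2}$, the supremum is finite, and $W(x_1,x_*)\le r_*^{-3\eta}$ for small $r_*$. So $x_1$ is close to $(p_0,0)$, $g(x_1)=r_1^{O(\eta^2)}$, and
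$$g(x)\le2g(x_1)W(x,x_1)^\eta\qquad(x\in V).$$
Let $\eta\to0$, call the resulting points $(p_j,r_j)$, and put $\ep_j=e_m(f;p_j,r_j)$. The last inequality gives convergence along a subsequence, and the bound on $e_m(U;\cdot)$. That bound implies $U=O(|x|^\sigma)$ at infinity for all $\sigma>s$. As $e_m(U;0,1)=1$, $U$ is not a polynomial. If the $\bar L_aU$ are polynomials, the growth of $U$ shows that they have degree $<m$, and \eqref{coef} gives the last assertion.
\end{proof}

Sequences of polynomials will always have bounded degree, and we pass to subsequences without comment.

\begin{lemma}\label{alg}
{\rm(a)} Every coordinate derivative of sufficiently high order is a sum of terms $DL^\beta$ and $D\bar L^\beta$, where $|\beta|=m+1$ and the operators $D$ have polynomial coefficients.

{\rm(b)} If $u\in\cA_m$, then $u$ is smooth wherever $\re u$ is. If $u_j\in\cA_m$ and $\re u_j$ is bounded in $\mathcal D'$ modulo polynomials, then so is $u_j$.

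{\rm(c)} Let $f$ be a continuous CR function of polynomial growth. If $c(L)f$ is a polynomial for some quadratic form $c\ne0$, then $f$ is a polynomial.
\end{lemma}

\begin{proof}
(a) Let $u$ be the class of $1$ in the algebra of left invariant operators modulo the left ideal generated by the $L^\beta,\bar L^\beta$. Then $v=\bar L_1^mu$ is annihilated by $\bar L_1$ and by $L_1^{2m+1}$. Applying $\bar L_1^{2m+1}L_1^{2m+1}$ gives $T^{2m+1}v=0$. Repeating this with $T^{2m+1}u$ in place of $u$ and a lower power of $\bar L_1$, we find that a power of $T$ annihilates $u$. By the commutation relations, so does every monomial $L^\alpha\bar L^\beta T^i$ of high degree. High coordinate derivatives are polynomial combinations of such monomials.

(b) Use (a) and $L^\beta u=2L^\beta\re u$. A sequence whose derivatives of some order are all bounded in $\mathcal D'$ is bounded modulo polynomials.

(c) A suitable $\bar L_a\bar L_b\,c(L)f$ is a nonzero multiple of $T^2f$. So $f$ is a polynomial in $w$ whose coefficients are entire functions of $z$ of polynomial growth.
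\end{proof}

\section{Proof of Theorem \ref{main}}

We will show that $F$ satisfies the hypotheses of the second part of Theorem \ref{abs}. We work near a point $0\in M$, in coordinates in which $M$ is given by $y:=\im w-\phi(z,\re w)=0$, with $\phi$ strictly convex and vanishing to second order at $0$. Let $D=\{y>0,\ \im w<h\}$ with $h$ small. By Lewy's theorem $F$ extends holomorphically to a slightly larger such cap, continuously up to $M$.

\begin{lemma}\label{cone}
After replacing $\rho$ by $-\rho$ if necessary, $\delta:=-\rho\circ F$ is positive on $\overline D\setminus M$, and
\begin{equation}\label{two}
|\Pi(F(Z),F(x))|\ge c\,\big(\delta(x)+|F(Z)-F(x)|^2\big)\qquad(Z,x\in\overline D).
\end{equation}
For each $x\in D$ there is $q(x)\in M\cap\overline D$ with $|\Pi(F(q(x)),F(x))|\le\delta(x)$.
\end{lemma}

\begin{proof}
The lines parallel to the $z_1$-axis cut the cap in discs with boundary on $M$. Let $u$ be holomorphic on the cap and continuous up to $M$, with at most one zero on $M$. Then $u$ has no zero off $M$. Indeed, with at most one exception the discs form a connected family on whose boundaries $u\neq0$, and some of them are tiny. By the argument principle the zero set of $u$ lies in the exceptional disc. If nonempty it would fill that disc, which is impossible.

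Apply this to $\Pi(F(\cdot),F(q))$, $q\in M$. It follows that $F(x)\ne F(q)$ for $x\notin M$, and the maximum principle on the discs extends \eqref{tr}, with $\ge$, to $p\in\overline D$. By \eqref{taylor}, for $x\notin M$ the function $\Pi(F(\cdot),F(x))$ has no zero on $M$, hence none at all. In particular $\rho(F(x))\ne0$. For $Z\in M$, \eqref{two} now follows from \eqref{taylor}. The maximum principle on the discs gives \eqref{two} in general, and also the point $q(x)$.
\end{proof}

From now on $l$ is the number of positive Levi eigenvalues of this $\rho$. At $Q\in M'$ we use coordinates $W=(z_+,z_-,w')\in\C^l\times\C^{N-l}\times\C$, depending continuously on $Q$, with $z_\pm$ affine and $w'=-2i\Pi(\cdot,Q)$, such that
$$\rho=-\im w'+|z_+|^2-|z_-|^2+O(|W|^3+|W||w'|).$$
If $Q=F(q)$ with $q\in M$, then \eqref{two} gives
\begin{equation}\label{par}
|w'|\ge c|W|^2\quad\text{on }F(\overline D).
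\end{equation}
Let $T_x$ denote these coordinates at $F(q(x))$, followed by division of $z_\pm$ by $\delta(x)^{1/2}$ and of $w'$ by $\delta(x)$.

The closure $\mathcal Q\subset\PP^{N+1}$ of the quadric $\im w'=|z_+|^2-|z_-|^2$ is the null set of a Hermitian form of signature $(l+1,N-l+1)$, which is negative on the side $\im w'>|z_+|^2-|z_-|^2$. By Lemma \ref{cone}, the points $T_xF(x)$ stay in a compact subset of this side. A \emph{negative plane} is a projective subspace of dimension $N-l$ on which the form is negative definite. The negative planes form a connected family.

\begin{lemma}\label{degree}
We have $l=n$. Given a compact family of negative planes, if $x$ is close enough to $M$, then $T_xF:D\to\PP^{N+1}$ meets each of them exactly once, counting multiplicity.
\end{lemma}

\begin{proof}
As $y(x)\to0$, the sets $T_xF(\partial D)$ accumulate only on $\mathcal Q$. For bounded sequences this is clear, and by \eqref{par} unbounded ones tend to the point at infinity of the $w'$-axis. So the preimage of a negative plane through $T_xF(x)$ is a nonempty compact analytic subset of $D$ defined by $l+1$ equations. Hence $l=n$, and $k:=N-n\le n$. The number of intersections does not depend on the plane. So it is the number of solutions in $D$ of $(z_+,w')\circ F=(0,i\ep)$, in the coordinates at $F(q)$, for small $\ep>0$. By \eqref{par} there is no solution on $\partial D$. The number is therefore independent of $q$ and $\ep$, and we take $q=0$.

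Choose an isometry $A:\C^k\to\C^n$. The form $\Lv$ vanishes on $I=\{(Au,u,0)\}$, so $I$ is isotropic for the contact structure. By Darboux's theorem $M'$ has, near $F(0)$, a smooth foliation by complex tangential leaves of real dimension $2k$, the central leaf being tangent to $I$. (In the Heisenberg group, take the left cosets of $I$.) By \eqref{curve}, $\Pi(P,P')=o(|P-P'|^2)$ when $P,P'$ lie on one leaf and tend to $F(0)$. By \eqref{tr}, a leaf therefore contains $F(p)$ for at most one $p\in M$ near $0$. Also by \eqref{curve}, the central leaf is a graph
$$(z_+,w')=S(z_-),\qquad S(u)=\big(Au+O(|u|^2),\,O(|u|^3)\big).$$

Extend the foliation off $M'$ by translations in $\im w'$. Let $\Xi(P)\in\C^{n+1}$ be the point at which the leaf through $P$ meets $\{z_-=0\}$. On a small cap $D_1$, the map $\Xi\circ F$ sends $M$ injectively into the hypersurface $M'\cap\{z_-=0\}$, and sends the interior to one side of it. Its degree over $(0,i\ep)$ thus equals the local degree of an injective map between manifolds of equal dimension, which is $\pm1$. The same holds for the degree over $0$ of
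$$(z_+,w')\circ F-t\,S(z_-\circ F)-(0,i\ep)$$
when $t=1$, since this map differs from $\Xi\circ F-(0,i\ep)$ by a matrix factor close to the identity. For $0\le t\le1$, a zero satisfies $|w'|\le\ep+C|W|^3$. So $|W|^2=O(\ep)$ by \eqref{par}, and $\rho\le-\ep+O(\ep^{3/2})<0$. No zero lies on $\partial D_1$, and the degree for $t=0$ is also $\pm1$. For $t=0$ the map is holomorphic, and for small $\ep$ all its zeros in $D$ lie in $D_1$.
\end{proof}

A \emph{chart} will be a projective coordinate system $W=(W_+,W_-)\in\C^{n+1}\times\C^k$ in which the negative side is $\<W,W\>:=|W_+|^2-|W_-|^2<1$. Let $B\subset\C^{n+1}$ be the unit ball. We consider the Hermitian forms
\begin{gather*}
g=-\partial\bar\partial\log y,\qquad g'=-\partial\bar\partial\log\delta,\\
g_0=-\partial\bar\partial\log(1-|Z|^2),\qquad g_0'=-\partial\bar\partial\log(1-\<W,W\>).
\end{gather*}

Let $S_x$ be the usual scaling of $D$, defined like $T_x$ at the point of $M$ below $x$, with $y(x)$ in place of $\delta(x)$. The domains $S_x(D)$ converge to $\Omega$ and lie in a fixed domain $\{\im w>c|z|^2\}$. By \eqref{two}, the function $\log\big(|\Pi(F(\cdot),F(x))|/(c\delta(x))\big)$ is nonnegative and pluriharmonic, and its value at $x$ is constant. Apply Harnack's inequality and \eqref{two}, and then interchange the two points. We find that when $S_x(Z)$ stays in a compact subset of $\Omega$,
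$$|\Pi(F(Z),F(x))|\asymp\delta(Z)\asymp\delta(x),\qquad|F(Z)-F(x)|^2=O(\delta(x)).$$
So the maps $T_xFS_x^{-1}$ form a normal family as $y(x)\to0$. Their limits take values on the negative side, and no two values of a limit are orthogonal. Composing with Cayley transforms and with automorphisms taken from compact sets, we obtain maps $G_x$, on domains exhausting $B$, with $G_x(0)=0$ in a chart; here $0$ corresponds to $x$. In $C^\infty$ of a fixed neighborhood of $0$,
\begin{equation}\label{err}
g=g_0+O(y(x)^{1/2}),\qquad g'=G_x^*g_0'+O(\delta(x)^{1/2}).
\end{equation}

If $G(0)=0$, $X$ is a holomorphic vector field, $\xi=dG(X)$ and $e$ is a vector, then at $0$
\begin{equation}\label{hess}
\partial_e\bar\partial_e\,G^*g_0'(X,X)=\<\partial_e\xi,\partial_e\xi\>+\<\xi,\xi\>\<G_e,G_e\>+|\<\xi,G_e\>|^2 .
\end{equation}
The same formula with $G=\mathrm{id}$ holds for $g_0$. Also $\partial_eG^*g_0'(v,v')=\<G_{ve},G_{v'}\>$ at $0$ for constant $v,v'$. The orthogonal complement of a positive $(n+1)$-plane is negative definite. Hence, for maps in a bounded family, if the $2$-jet of $G^*g_0'-g_0$ at $0$ is $O(\ep^2)$, then the $2$-jet of $G$ is within $O(\ep)$ of that of a linear isometry.

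\begin{lemma}\label{iso}
The eigenvalues of $g'$ with respect to $g$ tend to $1$ at $M$.
\end{lemma}

\begin{proof}
Let $G=(f,\varphi)$ be a limit of the $G_x$, composed with any automorphism of $B$ and written in any chart such that $G(0)=0$. The planes $W_+=a$, $|a|<1$, are negative. By Lemma \ref{degree} their preimages are single points depending holomorphically on $a$. In the limit we obtain a holomorphic map $H:B\to B$ with $H(f(Z))=Z$ whenever $|f(Z)|<1$. Then $H(0)=0$, and $f\circ H=\mathrm{id}$ by analytic continuation.

The Schwarz lemma gives $|Z|\le|f(Z)|$. This remains true after any element of $U(n+1,k)$ is applied to $G$. Taking the infimum over that group, we get $\<G(Z),G(Z)\>\ge|Z|^2$. So, with $\varrho=1-|Z|^2$,
$$\psi:=\log\frac{\varrho}{1-\<G,G\>}\ge0 .$$
In particular $E:=\partial\bar\partial\psi=G^*g_0'-g_0$ is semipositive at $0$, hence everywhere, the base point being arbitrary. Suppose $E(v,v)=0$ at $0$, and choose the chart so that $d\varphi(v)=0$. The equality case of the Schwarz lemma shows that $f$ is a linear isometry on $B\cap\C v$, so $\psi=0$ there. Thus $\psi$ vanishes on $B\cap V$, where $V=\ker E(0)$. Hence $\ker E\supset V$ on $B\cap V$. Exchanging base points shows that $\ker E=V$ there.

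Fix $p\in M$, and let $\Lambda$ be the upper limit at $p$ of the largest eigenvalue. It is finite by normality, and it remains to exclude $\Lambda>1$. For a suitable limit, $G^*g_0'\le\Lambda g_0$ on $B$, with equality on the first basis vector $e_1$ at $0$. Then $e_1\perp V$. Write $\partial_1G=(a,b)$, in a chart with $b(0)=0$ and $|a(0)|^2=\Lambda$. Multiplied by $\varrho$, the inequality on $e_1$ reads
\begin{equation}\label{theta}
e^\psi(|a|^2-|b|^2)+\varrho\,\big|\bar Z_1/\varrho+\partial_1\psi\big|^2-\Lambda-\Lambda|Z_1|^2/\varrho\le0 .
\end{equation}

Let $\mathcal C=\{Z\in B\cap V:a=a(0),\ b=0\}$, and let $Z_*\in\mathcal C$. Equality holds in \eqref{theta} at $Z_*$, so $e_1$ is an eigenvector of $E_*=E(Z_*)$ with respect to $g_0$, with eigenvalue $\Lambda-1$. Let $\eta$ be the component of $Z$ orthogonal to $V$, and $\varrho_*=\varrho(Z_*)$. Since $\psi$ and $d\psi$ vanish on $V$, there is a holomorphic quadratic form $h$ such that, as $Z\to Z_*$,
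$$\psi=E_*(\eta,\eta)+2\re h(\eta)+o(|\eta|^2),\qquad\partial_1\psi=(\Lambda-1)\bar Z_1/\varrho_*+\partial_1h+o(|\eta|).$$
Insert this in \eqref{theta}, and recall that $E_*$ is positive definite on $V^\perp$. We obtain $\re h_1+\Theta\le|b|^2$ near $Z_*$, where $h_1$ is holomorphic, $h_1(Z_*)=0$, and
$$\Theta=|a-a(0)|^2+\tfrac12E_*(\eta,\eta)+(\Lambda^2-\Lambda)|Z_1|^2/\varrho_* .$$

We claim that $\Theta\le2|b|^2$ near $Z_*$. Otherwise the curve selection lemma gives a real analytic arc issuing from $Z_*$ on which $\Theta>2|b|^2$. Complexify the arc. Both $\Theta$ and $|b|^2$ are squared norms of holomorphic maps. Comparing leading terms, we get $\Theta>|b|^2$ on small circles about the origin of the parameter. This is absurd, since $\re h_1$ has mean zero on these circles.

The claim shows that $\mathcal C$ is open and closed in $\{b=0\}$, and that near $\mathcal C$
\begin{equation}\label{loj}
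|Z_1|^2\le\frac{4\varrho}{\Lambda^2-\Lambda}\,|b|^2 .
\end{equation}
Fix $\ep>0$. For small $t$, an irreducible component through $te_1$ of the fibre $\{b=b(te_1)\}\cap\{\varrho>\ep\}$ stays in the neighborhood of $\mathcal C$ where \eqref{loj} holds. It has positive dimension, because $b$ has $k\le n$ components. The maximum principle for $Z_1$ on it gives
$$|t|^2\le C\ep\,|b(te_1)|^2\le C'\ep|t|^2,$$
with $C'$ independent of $\ep$. This is a contradiction for small $\ep$.
\end{proof}

Let $\ep(x)$ be the sum of $y(x)^{1/2}$, $\delta(x)^{1/2}$, and the distance of the $2$-jet of $G_x$ at $0$ from the linear isometries. By Lemma \ref{iso}, $\ep\to0$ at $M$.

\begin{lemma}\label{ric}
We have $\delta=O(y^{1/2})$. If $\ep=O(y^\theta)$ with $0<\theta<1/2$, then $\delta\asymp y$ and $F\in C^{1/2+\theta}$.
\end{lemma}

\begin{proof}
In Siegel coordinates a linear isometry is a quotient of an affine map by an affine function $\ell$, and the ratio of the defining functions is a constant times $|\ell|^{-2}$. Put $\chi=\partial_w\log(\delta/y)$. Comparing $2$-jets with such a map gives
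$$\chi_w=\chi^2+O(\ep/y^2),\qquad\chi_{\bar w}=O(\ep/y^2),\qquad F_{ww}=2\chi F_w+O(\ep\delta^{1/2}/y^2).$$
Along the segments parallel to the $\im w$-axis, $\xi=y\chi$ therefore satisfies
$$y\partial_y\xi=\xi+i\xi^2+O(\ep),\qquad y\partial_y\log\delta=1+2\re(i\xi).$$
Put $\kappa=\xi/(\xi-i)$. While $|\kappa|>10$, $\delta$ increases as $y$ decreases. But $\delta$ is bounded below on a small level $y=y_1$, and tends to $0$ uniformly at $M$. So each segment reaches $|\kappa|\le10$ at some height in a fixed interval $[y_2,y_1]$ with $y_2>0$. Where $|\kappa|\le10$ we have $y\partial_y\kappa=\kappa+O(\ep)$. Hence $\kappa$ and $\xi$ tend to $0$ uniformly, which gives the first assertion.

If $\ep=O(y^\theta)$, the same equation gives $\xi=O(y^\theta)$, so $\delta\asymp y$. By normality $F_w=O(y^{-1/2})$, and the complex tangential derivatives of $F$ are bounded. Thus $F_{ww}=O(y^{\theta-3/2})$. By integration $dF=O(y^{\theta-1/2})$, and the Hardy--Littlewood lemma applies.
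\end{proof}

\begin{lemma}\label{rate}
We have $g'=(1+O(y^{1/4}))g$.
\end{lemma}

\begin{proof}
For $p\in M$, let $\ell\ge0$ be the distance to the real tangent hyperplane at $p$. Work on $D\cap\{\ell<h'\}$, with $h'$ so small that the eigenvalues are close to $1$ there. Put $\beta=A(y^{1/4}+\ell)$, with $A$ large and independent of $p$. Then $|\partial\beta|_g\le C\beta$ and $-\partial\bar\partial\beta\ge\frac3{16}Ay^{1/4}g$. Since $\ell=O(y)$ above $p$, it suffices to show that the eigenvalues lie between $1-\beta$ and $1+\beta$. This is true where $\ell=h'$, and in the limit at $M$. So a largest violation, of size $\mu>0$, would occur at an interior point $x$, for an eigenvalue $\lambda$ and a unit eigenvector $v$. We apply \eqref{hess} to $G=G_x$ and a field with $X(0)=v$. The errors \eqref{err} are $O(y^{1/4})$.

Suppose $\lambda=1-\beta-\mu$. Choose $X$ so that $\partial_v\xi$ is orthogonal to the image of $dG$. Then $\<\partial_v\xi,\partial_v\xi\>\le0$, and $\partial_vX$ is small. The function $g'(X,X)-(1-\beta-\mu)g(X,X)$ has a minimum at $0$, so
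$$0\le2\lambda^2-2\lambda+\tfrac12\beta+Cy^{1/4}\le-\tfrac12\beta+Cy^{1/4}.$$
This is false for large $A$. Hence $g'\ge(1-C_1y^{1/4})g$.

Suppose $\lambda=1+\beta+\mu$. Take $X=v$. Since $k\le n$, there is a unit vector $e$ such that the $W_-$-component of $G_{ve}$ vanishes. At the maximum of $g'(v,v)-(1+\beta+\mu)g(v,v)$ we get
$$0\ge\lambda(g'(e,e)-1)+(\lambda^2-\lambda)|v\cdot\bar e|^2+(cA-C)y^{1/4}.$$
By the lower bound just proved, this too is false for large $A$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{main}:}
By Lemma \ref{rate} and interpolation, $G_x^*g_0'-g_0=O(y^{1/8})$ in $C^2$ near $0$. So $\ep=O(y^{1/16})$. By Lemma \ref{ric}, $F\in C^{9/16}$ and $\delta\asymp y$. By Lemma \ref{twice} below, $F$ has continuous complex tangential derivatives on $M$.

Take normal coordinates $(z,w)$ at $p\in M$, and let $L=\sum v_a\partial_{z_a}\ne0$. On the discs $\{(\zeta v,ir^2)\}\cap D$ the maximum principle gives $F=F(p)+\zeta LF(p)+o(r)$. By \eqref{taylor}, $\delta$ is there the sum of a harmonic function, of $-|\zeta|^2\Lv(LF,LF)$, and of $o(r^2)$. It vanishes on the boundary and is $\asymp r^2$ at the center. Hence $\Lv(LF,LF)>0$. Theorem \ref{abs} now shows that $F$ is smooth, and it is CR transversal by Remark \ref{rem}. \qed

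\section{Proof of Theorem \ref{abs}}

By Remark \ref{rem} it suffices to prove the second part, with $\gamma<1$. Fix $p_0\in M$. By Darboux's theorem we identify a neighborhood of $p_0$, as a contact manifold, with an open subset of $\HH$, so that the CR structure is the standard one at $p_0$. Suppose that $F$ has finite exponent $s$ at $p_0$. Clearly $s\ge\gamma$. Apply Lemma \ref{peak}, and write $r=r_j$, $\ep=\ep_j$.

After composing $U_j$ and $P_j$ with linear symplectic automorphisms of $\HH$ which tend to the identity, we may assume that the rescaled CR structure is standard at the origin. It is then spanned by fields
$$X_a=\bar L_a+\sum_b(b_{ab,j}\circ\tau_{0,r})L_b,$$
where the $b_{ab,j}$ are bounded in $C^\infty$ and vanish at $0$.

Call a sequence of smooth functions \emph{tame} if, in $C^\infty_{\rm loc}$, it is $O(r^{-C})$ for some $C$ and, for each $\sigma$, differs by $O(r^\sigma)$ from a sequence of polynomials. Tame sequences form an algebra which is closed under differentiation. If a tame sequence converges in $\mathcal D'$, its limit is a polynomial. We write $\equiv$ for equality modulo tame sequences. Since $F$ is CR, $X_aU_j=-\ep^{-1}X_aP_j\equiv0$. So the $\bar L_aU$ are polynomials, and $U$ is CR up to an element of $\cP_m$.

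\begin{lemma}\label{twice}
A CR function of class $C^\gamma$, $0<\gamma<1$, has exponent at least $2\gamma$ at each point.
\end{lemma}

\begin{proof}
So far we have used only that $F$ is CR. If $s<2\gamma$, then $P_j$ does not depend on $t$, and $|U_j(z,t)-U_j(z,t')|\le C\ep^{-1}r^{2\gamma}|t-t'|^\gamma\to0$. So the CR part of $U$ is an entire function of $z$ of polynomial growth. Then $U$ is a polynomial, which it is not.
\end{proof}

Thus $s>1$. Put $J=n(n+1)/2$. The next definition lists the properties that $U$ inherits from $F$.

\begin{Definition}
Let $s>1$ and $m=\lfloor s\rfloor$. A continuous CR map $R:\HH\to\C^k$, $k\le n$, is a \emph{model of order $s$} if:
\begin{enumerate}
\item[\rm(M1)] $e_m(R;p,r)\le Cr^s$ for all $p$ and $r$;
\item[\rm(M2)] $|R|^2=2\re u+q$, where $u\in\cA_m$ and $q$ is a polynomial;
\item[\rm(M3)] when $s\ge2$, there are $J+k-n$ pairs $(c,b)$, linearly independent at some point, for which $c(\bar L)u-b\cdot R$ is a polynomial. Here $c$ is a quadratic form and $b$ is a row vector. Their coefficients are polynomials, and are constants if $s=2$.
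\end{enumerate}
\end{Definition}

\begin{theorem}\label{liou}
Every model is a polynomial.
\end{theorem}

\noindent{\bf End of the proof of Theorem \ref{abs}:}
Put $a_j=\rho_W(P_j)$ and $u_j=\ep^{-1}a_j\cdot U_j$. For each $\eta>0$, $P_j$ is the composite of a bounded sequence in $\cP_m$ with the dilation by $r^{1-\eta}$. So $\rho(P_j)$ and $a_j$ are tame, $X^\beta a_j=O(r^{|\beta|-o(1)})$ in $C^\infty_{\rm loc}$, and one more differentiation gains a factor $r^{1-o(1)}$. Let $\mathcal H$ be the quadratic part of the Taylor series of $\rho$ at $F(p_0)$. From $\rho(P_j+\ep U_j)=0$ and $X_aU_j\equiv0$ we get
\begin{equation}\label{uj}
2\re u_j\equiv-\mathcal H(U)+o(1),\qquad X^\beta u_j\equiv\ep^{-1}(X^\beta a_j)\cdot U_j .
\end{equation}
The last expression tends to $0$ if $|\beta|=m+1$.

Suppose $u_j\equiv O(r^\sigma)$ in $\mathcal D'$ for an integer $\sigma<0$; this is true for some $\sigma$. Since $X_a-\bar L_a=O(r)$, \eqref{uj} shows that $\bar L^\beta u_j\equiv O(r^{\sigma+1})$ for $|\beta|=m+1$. The same then holds for $L^\beta u_j=2L^\beta\re u_j-\overline{\bar L^\beta u_j}$. By Lemma \ref{alg}(a), $u_j\equiv O(r^{\sigma+1})$. Iterating, we find tame polynomials $\pi_j$ such that $u_j-\pi_j$ converges in $\mathcal D'$ to some $u$. By \eqref{uj} we may assume $u\in\cA_m$, and $2\re u+\mathcal H(U)$ is a polynomial.

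Let ${\bf a}_j$ be the matrix with rows $a_j,r^{-1}X_1a_j,\dots,r^{-1}X_na_j$. It converges to the constant matrix ${\bf a}$ with rows $\partial\rho$ and $\Lv(\cdot,L_aF)$, evaluated at $p_0$. Choose the sign of $\rho$ so that $\Lv(LF,LF)>0$. By \eqref{sig}, ${\bf a}$ has rank $n+1$, and $\Lv$ is negative definite on its kernel, which has dimension $k=N-n\le n$. Choose linear coordinates in $\C^{N+1}=\C^{n+1}\times\C^k$ in which this kernel is the second factor and $\Lv=-|\cdot|^2$ on it.

Since ${\bf a}_jU_j\equiv(\ep u_j,\ep r^{-1}X_au_j)\equiv o(1)$, the vector ${\bf a}U$ is a polynomial. Hence $U=(0,R)+\pi$, where $R$ is CR and $\pi\in\cP_m$. The map $R$ satisfies (M1) and is not a polynomial. Up to a polynomial, $\mathcal H(U)=-|R|^2+2\re(h+\pi'\cdot R)$ with $h$ CR and $\pi'\in\cP_m$. This gives (M2), with $u+h+\pi'\cdot R$ in place of $u$. It is enough to check (M3) for $u$ itself, since this replacement only changes $b$ into $b+c(\bar L)\pi'$.

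For $|\beta|=2$ write $X^\beta a_j=\mu_{j\beta}{\bf a}_j+(0,\nu_{j\beta})$. The rows $\mu_{j\beta}$ and $\nu_{j\beta}$ are tame and $O(r^{2-o(1)})$, and their derivatives are $O(r^{3-o(1)})$. Now
$$\ep^{-1}\mu_{j\beta}{\bf a}_jU_j\equiv\mu_{j\beta}\cdot(u_j,r^{-1}X_au_j)\equiv o(1).$$
Let $U_j''$ be the second component of $U_j$. Then
$$X^\beta(u_j-\pi_j)-B_{j\beta}\cdot U_j''\equiv o(1),$$
where $B_{j\beta}$ is a polynomial within $o(1)$ of $\ep^{-1}\nu_{j\beta}$. If $s=2$ it can be taken constant.

These $J$ relations form a matrix $(I,-B_j)$. Normalize the exterior product of its rows so that it converges to a nonzero polynomial $J$-vector. Contraction with $J-1$ coordinate covectors gives combinations of the rows with convergent polynomial entries. Their limits span a space of dimension $J$ wherever the limiting $J$-vector is nonzero, and the corresponding relations pass to the limit. As $J\ge J+k-n$, (M3) holds. So $R$ is a model, which contradicts Theorem \ref{liou}. Therefore the exponent of $F$ is infinite at every point, and $F$ is smooth. \qed

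\section{Proof of Theorem \ref{liou}}

We need three lemmas. The first is a reflection principle with merely bounded coefficients.

\begin{lemma}\label{refl}
Let $f$ be a CR distribution on $\HH$ which is continuous, with exponent $>1$, on a nonempty open set $O$. Suppose that $\bar f\Delta=A$ almost everywhere on $O$, where $A$ and $\Delta\not\equiv0$ are polyanalytic and bounded near $O$. Then $f$ is a rational function of $(z,w)$.
\end{lemma}

\begin{proof}
Let right translations act on $\Omega=\HH\times(0,\infty)$ through the first factor. They preserve holomorphy in $t+iy$. Let $x_\zeta$ be the right translate of $x$ by $(h\zeta e_a,0)$, where $\zeta^4=1$, and put
$$\Phi_h(x)=\prod_\zeta\Delta(x_\zeta)\cdot\sum_\zeta\bar\zeta\,(A/\Delta)(x_\zeta).$$
On small half discs in $t+iy$ this function is holomorphic and uniformly bounded. Since $L_a\bar f=0$, its values on the diameter are $O(h^\sigma)$ for some $\sigma>1$. By the two constants theorem, $\Phi_h=o(h)$ on an open subset of $\Omega$. There $\Phi_h/h\to4\Delta^4L_a(A/\Delta)$. So $L_a(A/\Delta)=0$.

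Replace $\bar z$ by an independent variable $\chi$. Then $A/\Delta$ is annihilated by the fields $\partial_{z_a}+2i\chi_a\partial_w$. So it is locally of the form $g(\chi,w-2iz\cdot\chi)$ with $g$ holomorphic. As $A/\Delta$ is rational in $\chi$, $g$ is rational on all nearby lines with direction $(v,-2iz\cdot v)$, for $v\in\C^n$ and $z$ in an open set. These directions span $\C^{n+1}$. A holomorphic function which is rational in each variable separately is rational [BM, Chapter IX]. So $g$ is rational. Putting $\chi=\bar z$ and passing to $O$ gives $\bar f=g(\bar z,\bar w)$.
\end{proof}

\begin{lemma}\label{poles}
A rational model is a polynomial.
\end{lemma}

\begin{proof}
Write $u=\sum_{|\beta|\le m}\bar z^\beta h_\beta$. On an open set where $R$ is smooth, so is $u$. The identity $\bar u=|R|^2-q-u$ and \eqref{coef} express $\bar h_\beta$ there as a quotient of bounded polyanalytic functions. By Lemma \ref{refl} the $h_\beta$ are rational.

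Write $Z=(z,w)$ and $\zeta=(\chi,\tau)$. Let $\bar R(\zeta)=\overline{R(\bar\zeta)}$, and let $Q_Z$ be the hyperplane $\tau=w-2iz\cdot\chi$. Complexifying (M2) gives
$$R(Z)\cdot\bar R(\zeta)=\sum\chi^\beta h_\beta(Z)+\sum z^\beta\bar h_\beta(\zeta)+q\qquad(\zeta\in Q_Z).$$
Suppose that $R$ has a pole of order $\mu$ along an irreducible hypersurface $X=\{a=0\}$, and let $A=a^\mu R|_X$. The $Q_Z$, $Z\in X$, sweep out a Zariski dense set. Multiply the identity by $a^\mu$ and restrict to $X$. We find that for $Z$ in a Zariski open set $X_0\subset X$, on which $A\neq0$, the function $A(Z)\cdot\bar R$ is a polynomial of degree $\le m$ on $Q_Z$.

Since $\dim X=n>k-1$, there is an irreducible algebraic curve $\Gamma\subset X_0$ on which $A$ is proportional to a fixed vector $\xi\ne0$. The function $f=\xi\cdot\bar R$ has a pole along the conjugate hypersurface $X^*$, because $\xi\cdot\overline{A(Z)}\ne0$ on $\Gamma$. But $f$ is a polynomial on each $Q_Z$, $Z\in\Gamma$. So for generic $\zeta\in X^*$ the hyperplane $\{Z:\zeta\in Q_Z\}$ misses $\Gamma$. It must then pass through one of the finitely many points which complete $\Gamma$ in $\PP^{n+1}$. By irreducibility one such point $Z_*$ serves for all $\zeta\in X^*$. So $X$ is the polar hyperplane of $Z_*$, and its closure contains $Z_*$. This means that $Z_*\in\HH$ and that $X$ is the complex tangent hyperplane at $Z_*$.

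This applies to every polar component. After a translation $X=\{w=0\}$, and no other component passes through $0$. Expand $R$ near $0$ in monomials $z^\alpha w^i$, $i\ge-\mu$. By (M1), the parts of weighted degree less than $s$ are polynomials. So a monomial with $i<0$ can occur only if $|\alpha|+2i\ge m$, and then its ordinary degree $|\alpha|+i$ exceeds $m$. But each part of $f$ of ordinary degree greater than $m$ vanishes on the infinitely many hyperplanes $Q_Z$, $Z\in\Gamma$, and so is zero. Hence $f$ has no pole along $X^*$, a contradiction.
\end{proof}

The third lemma concerns the Gauss equation. We identify quadratic forms $c(L)=\sum c_{ab}L_aL_b$ with tensors $c\in S^2\C^n$, and write $vv'$ for the symmetric product. A \emph{trace form} is a sesquilinear form $D_A(c,c')=\<(I\otimes A)c,c'\>$, where $A$ is an $n\times n$ matrix. In this section $\<\,,\>$ is the standard inner product.

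\begin{lemma}\label{gauss}
Let $\Sigma$ be a set of semipositive Hermitian forms on a subspace $\mathcal C\subset S^2\C^n$, any two of which differ by a trace form. Suppose that the null space $N_G$ of each $G\in\Sigma$ has codimension at most $n-1$ in $S^2\C^n$. Then there is a finite set of nonzero vectors $v$ such that each $N_G$ contains one of the $v^2$.
\end{lemma}

\begin{proof}
The set $Z_G=\{v\ne0:v^2\in N_G\}$ is defined by at most $n-1$ quadrics, so it is nonempty. Consider the $v\ne0$ such that $v^2\in\mathcal C$ and $G(v^2,\cdot)=\<vv',\cdot\>$ on $\mathcal C$ for some $v'$. They form a constructible set which does not depend on $G$ and contains every $Z_G$. Divide it into finitely many connected smooth algebraic pieces $Y$. We show that, for each $Y$, the sets $Z_G\cap Y$ are totally ordered by inclusion. By the Noetherian property there is then a smallest nonempty one, if any, and we choose $v$ in it.

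Let $G-G'=D_A$ on $\mathcal C$, with $A\ne0$ Hermitian. Since $D_A(v^2,v^2)=|v|^2\<Av,v\>$, it suffices to show that $\<Av,v\>$ does not change sign on $Y$. Normalize $A$ to have norm $1$, and let $a_i$ be its eigenvalues. Those of $D_A$ are $(a_i+a_j)/2$, $i\le j$. As $D_A\le0$ on $N_G$ and $D_A\ge0$ on $N_{G'}$, at most $n-1$ of them have either sign.

It follows that both $1$ and $-1$ are eigenvalues of $A$. Let $V_\pm$ be their eigenspaces and $V_0$ the orthogonal complement, with dimensions $m_\pm$ and $m_0$. The number of nonzero eigenvalues of $D_A$ is at least
$$\sum_\pm\big(\tfrac12m_\pm(m_\pm+1)+m_\pm m_0\big)\ge(2m_+-1)+(2m_--1)+2m_0=2n-2 .$$
So equality holds, $A=0$ on $V_0$, and $N_G$ is a maximal nonpositive subspace for $D_A$. It therefore contains the kernel $V_+V_-+S^2V_0$ of $D_A$.

Suppose that $\<Av,v\>=|v_+|^2-|v_-|^2$ changes sign on $Y$. On a Zariski open part of $Y$ we have $v_\pm\ne0$, and $v'$ can be chosen rational in $v$. Since $vv'$ is orthogonal to $V_+V_-+S^2V_0$, we get $v_0v_0'=0$ and $v'_\pm=\pm\kappa v_\pm$ with $\kappa$ rational. Thus $G(v^2,v^2)=\kappa|v|^2\<Av,v\>$. The function $\kappa$ is real on an open set, hence constant, and it is zero because $G\ge0$. So $G(v^2,v^2)=0$ on $Y$. The same holds for $G'$. Hence $\<Av,v\>=0$ on $Y$, a contradiction.
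\end{proof}

\noindent{\bf End of the proof of Theorem \ref{liou}:}
Suppose that $R$ is a nonpolynomial model of order $s$, with $k$ as small as possible. Its components are linearly independent over $\C$ modulo polynomials. Indeed, a polynomial component could be deleted after a unitary change, at the cost of at most one relation in (M3). We distinguish three cases.

\medskip
\noindent{\bf Case 1: $1<s<2$.}
Let $\mathcal K=\re\cA_1$. A sequence in $\mathcal K$ which converges in $\mathcal D'$ can be written as $\re u_j$ with $u_j\in\cA_1$ bounded. To see this, write $u_j=\pi_j+O(1)$ by Lemma \ref{alg}(b). The polynomials $\re\pi_j$ and $\bar L^\beta\pi_j$, $|\beta|=2$, are bounded. By linear algebra, $\pi_j$ differs by a bounded sequence from a purely imaginary element of $\cA_1$, which we discard. In particular $\mathcal K$ is sequentially closed.

If $q$ has degree $i\ge4$, its top part is the limit of $r^{-i}(q-|R|^2)\circ\tau_{0,r}$ as $r\to\infty$, and so lies in $\mathcal K$. All real polynomials of degree $\le3$ lie in $\mathcal K$. So we may assume $q=0$. On $\Omega$ put
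$$\psi=(2\re u-|R|^2)/y,\qquad E=\partial\bar\partial\psi,\qquad g=-\partial\bar\partial\log y .$$
The form $E$ depends only on $R$. For a purely imaginary $u\in\cA_1$ is a polynomial by Lemma \ref{alg}(a), so $\re u=y\psi_0$ on $\Omega$ with $\psi_0$ a polynomial. Since $\re u$ has no term of degree $\ge2$ in both $Z$ and $\bar Z$, $\psi_0$ has no mixed terms. Also, $E$ is unchanged when an affine function $P(z)$ is subtracted from $R$, as one sees on replacing $u$ by $u-\bar P\cdot R+|P|^2/2$.

Consider all CR maps $R:\HH\to\C^k$ with $|R|^2\in\mathcal K$ which satisfy (M1) with a fixed constant. This family is compact modulo affine functions of $z$, and $E$ depends continuously on $R$. It is invariant under $R\mapsto r^{-s}R\circ\tau_{p,r}$. With $\alpha=s-1$, the supremum and the infimum of $E(v,v)/(y^\alpha g(v,v))$, over the family and over all tangent vectors $v$ to $\Omega$, are therefore attained at the point $(0,i)$.

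Pass to the ball by $z=\zeta'/\ell$, $w=i(1-\zeta_{n+1})/\ell$, where $\ell=1+\zeta_{n+1}$. Then $y=(1-|\zeta|^2)/|\ell|^2$. The function $(1-|\zeta|^2)\psi+|\ell R|^2$ is the real part of a function which is affine in $\bar\zeta$. Let $\sigma$ be the Hessian of $\ell R$ at $0$. For unit vectors $v,e$ we get, at $0$,
$$\partial_e\bar\partial_eE(v,v)=-|\sigma(v,e)|^2+E(v,v)+E(e,e)+2\re\big(\<v,e\>E(e,v)\big).$$
Let $\lambda$ be one of the two extreme values, attained at $v$. Then $E(e,v)=\lambda\<e,v\>$, and $\partial_e\bar\partial_e\big(E(v,v)-\lambda y^\alpha g(v,v)\big)$ equals
$$-|\sigma(v,e)|^2+E(e,e)+\lambda\big(|\<v,e\>|^2+\alpha-\alpha^2|e_{n+1}|^2\big).$$
At a negative minimum this is negative for $e=v$, which is impossible. So $E\ge0$. At a positive maximum choose $e$ with $\sigma(v,e)=0$, as we may because $k\le n$. The expression is then positive, which is again impossible. So $\psi$ is pluriharmonic. Applying $\partial_v\partial_e\bar\partial_v\bar\partial_e$ to $y\psi$ in $\Omega$ shows that $R$ is affine, a contradiction.

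\medskip
\noindent{\bf Case 2: $s>2$.}
We first show that $R$ is smooth on some open set. Let $\cM$ be the continuous matrix whose rows are $b-c(\bar L)\bar R$, for the pairs in (M3). It has $k$ columns and at least $k$ rows. Take an open set on which the pairs are independent and $\cM$ has constant rank $\nu$. Suppose that $R$ has finite exponent $s'\ge s$ at a point $p_0$ of this set. Apply Lemma \ref{peak}, write $\tau_j=\tau_{p_j,r_j}$, and put
\begin{equation}\label{reblow}
u_j=\ep_j^{-2}\big(u\circ\tau_j-\bar P_j\cdot R\circ\tau_j\big)\in\cA_{\lfloor s'\rfloor}.
\end{equation}
Then $2\re u_j=|U_j|^2$ modulo polynomials. So $u_j$ is bounded modulo polynomials. For each pair $(c,b)$, with coefficients composed with $\tau_j$, we have modulo polynomials
$$\ep_jr_j^{-2}c(\bar L)u_j=\big(b-r_j^{-2}c(\bar L)\bar P_j\big)\cdot U_j .$$
Since $\ep_jr_j^{-2}\to0$, it follows that $\cM(p_0)U$ is a polynomial.

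If $\nu<k$, let $\xi\neq0$ be any right null vector of $\cM(p_0)$, and let $\eta\ne0$ be a left null vector. The corresponding combination $c_\eta$ of the forms $c$ at $p_0$ is nonzero, since the pairs are independent. We have $\cM\circ\tau_j=\cM_j-\ep_jr_j^{-2}\mathcal N_j$, where the $\cM_j$ are polynomials tending to $\cM(p_0)$, and the rows of $\mathcal N_j$ are $c(\bar L)\bar U_j$. After constant changes of bases, consider the minor of order $\nu+1$ obtained by bordering an invertible block of $\cM(p_0)$ with $\eta$ and $\xi$. It vanishes on $\cM\circ\tau_j$, and its value on $\cM_j$ is a polynomial. Its differential at $\cM(p_0)$ is a nonzero multiple of $\mathcal N\mapsto\eta\mathcal N\xi$. Dividing by $\ep_jr_j^{-2}$, we conclude that $c_\eta(\bar L)\bar U\cdot\xi$ is a polynomial. Since $U$ is CR up to a polynomial, Lemma \ref{alg}(c) shows that $\<U,\xi\>$ is a polynomial.

So for every value of $\nu$, $U$ is a polynomial, which is absurd. Hence $R$, and with it $u$, is smooth on an open set $O$.

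Let $m_1\ge\max(m,\deg q)$. For $|\beta|>m_1$, (M2) gives $L^\beta R\cdot\bar R=L^\beta u$ on $O$. We claim that the vectors $L^\beta R$, $|\beta|>m_1$, span $\C^k$ somewhere in $\Omega$. Fix $(z_0,w_0)\in\Omega$. Choose $m_2$ so large that the parts $T_a$ of the Taylor series of the $R_a$ with ordinary degrees in $(m_1,m_2]$ are linearly independent. If the claim fails, the minors of order $k$ vanish identically, even with $\bar z$ replaced by an independent variable $\chi$. Then each hyperplane $w-w_0=2i\chi\cdot(z-z_0)$ lies in the zero set of a nontrivial combination of the $T_a$. But these hyperplanes form a family of dimension $n$, the combinations form a $\PP^{k-1}$, and each combination vanishes on only finitely many hyperplanes. This proves the claim.

By Cramer's rule and Lemma \ref{refl}, $R$ is rational. This contradicts Lemma \ref{poles}.

\medskip
\noindent{\bf Case 3: $s=2$.}
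No nontrivial relation in (M3) has $c=0$. So there is a homogeneous quadratic map $\pi(z)$ with $c(\bar L)\bar\pi=b$ for all the pairs. Replace $R$ and $u$ by $R-\pi$ and $u-\bar\pi\cdot R$. Then $c(L)\bar u$ is a polynomial for all $c$ in a subspace $\mathcal C\subset S^2\C^n$ of codimension $n-k$. For $x\in\Omega$ define a linear map $\omega_x:\mathcal C\to\C^k$ by $\omega_x(c)=c(L)R(x)$.

We claim that $\omega$ is bounded. If $x$ lies above $p\in\HH$ at height $r^2/2$, let $r^2e(x)$ be the distance on $B(p,r)$ from $R$ to the CR elements of $\cP_2$. Since $R$ is CR and $\cP_2$ has finite dimension, this is comparable to $e_2(R;p,r)$. So $e$ is bounded. By the Cauchy estimates, the gradient of $\omega$ in the Bergman metric is $O(e)$. Let $d_\Omega$ be the Bergman distance. Call $x$ an \emph{$\eta$-peak} if
$$e(x')\le2e(x)\exp(\eta\,d_\Omega(x,x'))\quad\text{for all }x'.$$
For any $x$, a point at which $e(\cdot)\exp(-\eta\,d_\Omega(x,\cdot))$ reaches half of its supremum is an $\eta$-peak. Hence $e$ decays exponentially with the distance from the set of $\eta$-peaks. By integrating along almost shortest geodesics to this set, we see that $\omega$ is bounded if it is bounded on the $\eta$-peaks for some $\eta>0$.

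Otherwise there are $(1/j)$-peaks $x_j$ with $|\omega_{x_j}|\to\infty$. Let $(p_j,r_j)$ correspond to $x_j$, and put $\ep_j=r_j^2e(x_j)$. Define $U_j$ as in Lemma \ref{peak}, using best CR approximations $P_j$, and define $u_j\in\cA_2$ by \eqref{reblow}. As in that lemma, $U_j$ converges to a nonpolynomial CR map $U$ satisfying (M1). By Lemma \ref{alg}(b), $u_j$ converges modulo polynomials, which gives (M2). For $c\in\mathcal C$, the function
$$\bar c(\bar L)u_j+\ep_j^{-1}\,\overline{c(L)P_j}\cdot U_j$$
is a polynomial. These relations form a space of constant pairs of dimension $J+k-n$, and its limit in the Grassmannian gives (M3). For some $c$, the vector $\ep_j^{-1}c(L)P_j=\omega_{x_j}(c)/e(x_j)+O(1)$ is unbounded. So the limit contains a pair $(0,b)$ with $b\ne0$, and $b\cdot U$ is a polynomial. This contradicts the minimality of $k$, and proves the claim.

Thus $\omega$ has vertical limits almost everywhere on $\HH$. Approximating $R$ by its smooth translates $R(z,w+iy)$, we get from (M2)
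$$\omega(c)\cdot\bar R=c(L)u+\text{polynomial}\qquad(c\in\mathcal C).$$
The right side is therefore locally bounded on $\HH$, and its polyanalytic extension is locally bounded up to $\HH$. If $\omega$ had rank $k$ somewhere in $\Omega$, Cramer's rule and Lemmas \ref{refl} and \ref{poles} would make $R$ a polynomial. So $\ker\omega_x$ has codimension at most $(n-k)+(k-1)=n-1$ in $S^2\C^n$, for almost every $x\in\HH$.

For a distribution $f$, let $\Gamma(f)$ be the form $(c,c')\mapsto c(L)\bar c'(\bar L)f$ on $\mathcal C$, taken modulo trace forms. Every term produced by a commutator $[\bar L_a,L_b]$ is a trace form. Hence $\Gamma(u)$ and $\Gamma(\bar u)$ are polynomials, and so is $\Gamma(|R|^2)$. For the same reason, $\Gamma(|f|^2)$ is the class of $c(L)f\cdot\overline{c'(L)f}$ when $f$ is a smooth CR map. Using the translates of $R$ again, we see that $\Gamma(|R|^2)$ is almost everywhere the class of
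$$G_x(c,c')=\omega_x(c)\cdot\overline{\omega_x(c')}.$$
A bounded polynomial is constant, so Lemma \ref{gauss} applies to the forms $G_x$. It gives $v\ne0$, with $v^2\in\mathcal C$, such that $\omega(v^2)=0$ on a set of positive measure. Then $\omega(v^2)$ vanishes identically, and $R$ is a polynomial by Lemma \ref{alg}(c). This contradiction completes the proof. \qed

\section{Proof of Theorem \ref{an}}

We know that $F$ is smooth and CR transversal. Fix $p\in M$, with coordinates in which $M$ is strictly convex at $p$. Then $F$ is holomorphic on the convex side and smooth up to $M$.

We use the following theorem of Lamel and Mir [LM2]. A formal CR transversal holomorphic map between real analytic Levi-nondegenerate hypersurfaces converges if the hypersurfaces have the same signature or the same cosignature. Here these terms refer to the smaller and to the larger of the numbers of positive and of negative Levi eigenvalues. In our case the larger number is $n$ for both $M$ and $M'$. So the Taylor series of $F$ at $p$ converges to a holomorphic map $F_0$ which sends $M$ into $M'$. It remains to show that $U=F-F_0$ is zero. We reduce this to a local Hopf lemma of the kind found in [BR] and [HK].

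A complex line through $p$ transversal to $M$ meets $M$ in a real analytic curve. Parametrize the curve by a real variable $\tau$ vanishing at $p$, and complexify so that an upper half disc corresponds to the convex side. Let $L_1,\dots,L_n$ be a real analytic frame of $T^{1,0}M$. Then $V=(U,L_1U,\dots,L_nU)$ extends from the curve holomorphically to the half disc, and is flat at $0$.

On the curve, the equations $\rho(F,\bar F)=0$ and $\rho_{\bar W}(F,\bar F)\cdot\overline{L_aF}=0$ take the form $\Theta_a(\tau,U,\bar V)=0$, $0\le a\le n$. Here $\Theta_a$ is holomorphic and $\Theta_a(\tau,0,0)=0$. Define $f_a=\Theta_a(\tau,U,0)$ and $\bar g_a=\Theta_a(\tau,0,\bar V)$. Both $f_a$ and $g_a$ extend holomorphically to the half disc and are flat at $0$. For real $\tau\to0$ we have $f_a+\bar g_a=O(|U||V|)$. Hence
$$|f_a|^2+\re(f_ag_a)=o(|U|^2),\qquad2\re f_0+\Lv(U,U)=o(|U|^2).$$
Moreover $(f_0,\dots,f_n)={\bf a}U+o(|U|)$, where ${\bf a}$ is the matrix of Section 4, and $\Lv$ is negative definite on $\ker{\bf a}$. So for large $C$ the function $Y=2f_0-C\sum f_ag_a$ satisfies $\re Y\ge c|U|^2$ on an interval $[-\ep,\ep]$.

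Since $Y$ is flat at $0$, the integral of $\tau^{-2j}Y$ over this interval can be moved to the upper semicircle. This gives
$$\int_{-\ep}^{\ep}(\ep/\tau)^{2j}|U|^2\,d\tau\le C'\qquad\text{for all }j .$$
Hence $U=0$ on the interval, and so on the part of the line which lies on the convex side near $p$. As the line was arbitrary, $F=F_0$ near $p$. \qed

\begin{thebibliography}{BER}
\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton Univ. Press, 1999.
\bibitem[BR]{BR} M. S. Baouendi and L. P. Rothschild, A local Hopf lemma and unique continuation for harmonic functions, Internat. Math. Res. Notices (1993).
\bibitem[BX1]{BX1} S. Berhanu and M. Xiao, On the $C^\infty$ version of the reflection principle for mappings between CR manifolds, Amer. J. Math. 137 (2015).
\bibitem[BX2]{BX2} S. Berhanu and M. Xiao, On the regularity of CR mappings between CR manifolds of hypersurface type, Trans. Amer. Math. Soc. 369 (2017); arXiv:1411.2043.
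\bibitem[BM]{BM} S. Bochner and W. T. Martin, \emph{Several Complex Variables}, Princeton Univ. Press, 1948.
\bibitem[CM]{CM} H.-D. Cao and N. Mok, Holomorphic immersions between compact hyperbolic space forms, Invent. Math. 100 (1990).
\bibitem[Do]{Do} A. Dor, Proper holomorphic maps between balls in one co-dimension, Ark. Mat. 28 (1990).
\bibitem[EHZ]{EHZ} P. Ebenfelt, X. Huang and D. Zaitsev, Rigidity of CR-immersions into spheres, Comm. Anal. Geom. 12 (2004).
\bibitem[Fe]{Fe} C. Fefferman, The Bergman kernel and biholomorphic mappings of pseudoconvex domains, Invent. Math. 26 (1974).
\bibitem[Fo]{Fo} F. Forstneri\v c, Extending proper holomorphic mappings of positive codimension, Invent. Math. 95 (1989).
\bibitem[GL]{GL} J. Greilhuber and B. Lamel, Regularity of CR maps into uniformly pseudoconvex hypersurfaces and applications to proper holomorphic maps, arXiv:2302.14016.
\bibitem[H+]{H+} K. Huang, J. Park, A. Skenderi, J. A. Srimurthy, R. Wen and A. Zimmer, Rigidity of proper holomorphic maps between balls with H\"older boundary regularity, arXiv:2602.05795.
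\bibitem[Hu]{Hu} X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, J. Differential Geom. 51 (1999).
\bibitem[HK]{HK} X. Huang and S. G. Krantz, A unique continuation problem for holomorphic mappings, Comm. Partial Differential Equations 18 (1993).
\bibitem[KLX]{KLX} I. Kossovskiy, B. Lamel and M. Xiao, Regularity of CR-mappings into Levi-degenerate hypersurfaces, arXiv:1609.00652.
\bibitem[Kr]{Kr} S. G. Krantz, Lipschitz spaces on stratified groups, Trans. Amer. Math. Soc. 269 (1982).
\bibitem[LM1]{LM1} B. Lamel and N. Mir, On the $C^\infty$ regularity of CR mappings of positive codimension, Adv. Math. 335 (2018).
\bibitem[LM2]{LM2} B. Lamel and N. Mir, Convergence and divergence of formal CR mappings, Acta Math. 220 (2018), 367--406.
\bibitem[LM3]{LM3} B. Lamel and N. Mir, Regularity of CR mappings of abstract CR structures, Internat. J. Math. 31 (2020).
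\bibitem[Mi1]{Mi1} N. Mir, Analytic regularity of CR maps into spheres, Math. Res. Lett. 10 (2003), 447--457.
\bibitem[Mi2]{Mi2} N. Mir, Holomorphic deformations of real-analytic CR maps and analytic regularity of CR mappings, J. Geom. Anal. 27 (2017).
\bibitem[PS]{PS} S. Pinchuk and A. Sukhov, Extension of CR maps of positive codimension, Proc. Steklov Inst. Math. 253 (2006).
\bibitem[PT]{PT} S. Pinchuk and Sh. Tsyganov, The smoothness of CR-mappings between strictly pseudoconvex hypersurfaces, Math. USSR-Izv. 35 (1990).
\bibitem[Si]{Si} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem[We]{We} S. M. Webster, On the proof of Kuranishi's embedding theorem, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989).
\end{thebibliography}

\end{document}
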